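\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathcal M}
\newcommand{\gro}{\mathbf g}
\newcommand{\hV}{\widehat V}
\newcommand{\hB}{\widehat B}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{MainTh}{Main theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[Growth of characters and reduction]{Growth of characters and reduction\\ of quasi-lisse vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

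\begin{document}

\begin{abstract}
We prove that the growth (effective central charge) of a simple quasi-lisse vertex operator algebra is the sum of two terms: the dimension of any component of its associated variety, and the growth of a simple lisse vertex algebra obtained by reduction at a generic point of that component. Consequently the growth is at least the dimension of the associated variety, with equality if and only if the algebra embeds densely in a completed $\beta\gamma$ system of that dimension. This establishes for vertex algebras the anomaly matching on the Higgs branch predicted in physics, and extends to all simple quasi-lisse vertex operator algebras a relation known for the Drinfeld-Sokolov reduction at admissible levels.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between the character of a vertex algebra and the geometry of its associated variety.

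\medskip

Let $V=\bigoplus_{\Delta\ge 0}V_\Delta$ be a conical vertex algebra, for instance a finitely strongly generated vertex operator algebra with $V_0=\C$. Let $R_V=V/C_2(V)$ be Zhu's Poisson algebra and $X_V$ its maximal spectrum, the associated variety of $V$. One calls $V$ \emph{lisse} if $R_V$ is finite-dimensional, and \emph{quasi-lisse} if $X_V$ has finitely many symplectic leaves (\cite{A2,AK}). Set
\[
\chi_V(t)=\sum_\Delta e^{-t\Delta}\dim V_\Delta,\qquad
\gro(V)=\frac{6}{\pi^2}\limsup_{t\to +0}\,t\log\chi_V(t).
\]
The number $\gro(V)$ is the \emph{growth} of $V$. For positive functions we write $f_1\preceq f_2$ if $f_1(t)\le Ct^{-A}f_2(t)$ on $(0,1]$ for some constants $A,C$, and $f_1\asymp f_2$ if $f_1\preceq f_2\preceq f_1$.

Our model is the quantized Drinfeld-Sokolov reduction (\cite{FF,FKW}). Let $\g$ be a simple Lie algebra and $k=-h^\vee+p/q$ a principal admissible level with $q\ge h$. Arakawa's vanishing theorem \cite{A1} shows that the reduction of the simple affine vertex algebra $L_k(\g)$ is concentrated in degree zero, and so determines the character of $H^0(L_k(\g))$. The growth of $L_k(\g)$ is $(1-h^\vee/pq)\dim\g$ (\cite{KW}), and that of the reduction is $\operatorname{rank}\g-h^\vee\dim\g/pq$. Moreover the reduction is lisse and $X_{L_k(\g)}$ is the nilpotent cone (\cite{A3}). Hence
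\begin{equation}\label{eq:model}
\gro(L_k(\g))=\dim X_{L_k(\g)}+\gro\big(H^0(L_k(\g))\big).
\end{equation}
A general quasi-lisse vertex algebra has no currents from which to build a BRST complex, and no known character formula. We show that \eqref{eq:model} holds for it nevertheless.

\medskip

Let $S_d$ be the $\beta\gamma$ system with $d$ generators ($d/2$ pairs), all of weight $1/2$. For a graded vertex algebra $W=\bigoplus_{h\in\C}W_h$, put $S_d\hot W=\prod_{\Delta,h}(S_d)_\Delta\otimes W_h$, and define $\chi_W$ and $\gro(W)$ using the real parts of the weights $h$.

\begin{MainTh}
Let $V$ be a simple conical quasi-lisse vertex algebra and $Z$ an irreducible component of $X_V$, of dimension $d$. Then there exist a simple graded lisse vertex algebra $W$ and an injective homomorphism $V\to S_d\hot W$ with dense image, such that
\begin{enumerate}
\item $\chi_V(t)\asymp e^{\pi^2d/6t}\chi_W(t)$, and in particular
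\[
\gro(V)=\dim Z+\gro(W);
\]
\item $\gro(V)=\dim Z$ if and only if $W=\C$.
\end{enumerate}
\end{MainTh}

This is Theorem \ref{Th:main} below. Thus the character bounds $\dim X_V$, and decides whether $V$ has a formal realization by $\dim X_V$ free bosons alone. The central step does not use the quasi-lisse condition. It says that, for any simple conical $V$, every nonzero quotient of the completion of $V$ at any point of $X_V$ has the same size as $V$, up to a power of $t$ (Theorem \ref{Th:estimate}).

\medskip

Beem and Rastelli \cite{BR} conjectured that the Higgs branch of a four-dimensional $\mathcal N=2$ superconformal field theory is the associated variety of its vertex algebra. When this algebra is purely even, its growth is expected to be $48(c-a)$, where $a$ and $c$ are the Weyl anomalies (\cite{DK,BR}). Part (1) is then the matching of $c-a$ on the Higgs branch (see \cite{STZ}). Beem, Meneghelli and Rastelli \cite{BMR} proposed that such vertex algebras are realized by $\dim X_V$ chiral bosons and a lisse vertex algebra, and verified this in examples, some of which go back to Adamovi\'c \cite{Ad}. For admissible affine vertex algebras and their $W$-algebras, formulas like \eqref{eq:model} are obtained from the explicit characters; see \cite{AEM}. For general quasi-lisse vertex algebras, modularity of characters is proved in \cite{AK,AEL}. We know of no earlier general result that relates their asymptotics to $\dim X_V$.

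The embedding is constructed by a vertex algebra form of a familiar argument: the splitting theorems of Weinstein \cite{We} and Kaledin \cite{Ka}, their quantization by Losev \cite{Lo}, and the factoring out of free fields by Goddard and Schwimmer \cite{GS}. For the microlocalization of vertex algebras see \cite{AKM}. Our contribution is the comparison of characters and the criterion (2). Our embedding is formal, whereas those of \cite{Ad,BMR} are algebraic; see Remark \ref{Rem:final}.

\medskip

The plan is as follows. Section \ref{sec:pre} fixes the notation, and section \ref{sec:mon} contains two results on monomial bases. In section \ref{sec:comp} we complete $V$ at a point of $X_V$, and in section \ref{sec:est} we estimate the size of the completion. In section \ref{sec:split} we split off a $\beta\gamma$ system, using the vanishing of a variational cohomology. Section \ref{sec:red} constructs $W$. The main theorem is proved in section \ref{sec:main}.

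\section{Preliminaries}\label{sec:pre}

\subsection{Vertex algebras}
All vertex algebras are complex and purely even; see \cite{K} for the basic facts. We write $\1$ for the vacuum, $T$ for the translation operator, $a(z)=\sum a_{(n)}z^{-n-1}$, and $[a_\lambda b]=\sum_{n\ge0}\lambda^n a_{(n)}b/n!$. We use the identities
\begin{align}
&[a_{(m)},b_{(n)}]=\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m+n-j)},\label{eq:comm}\\
&(a_{(m)}b)_{(n)}=\sum_{j\ge0}(-1)^j\binom mj\big(a_{(m-j)}b_{(n+j)}-(-1)^mb_{(m+n-j)}a_{(j)}\big),\label{eq:assoc}\\
&[a_\lambda b]=-[b_{-\lambda-T}a],\qquad
[a_\lambda[b_\mu c]]-[b_\mu[a_\lambda c]]=[[a_\lambda b]_{\lambda+\mu}c].\label{eq:jac}
\end{align}

Following \cite{AK}, we call $V$ \emph{conical} if it is finitely strongly generated and has a conformal vector $\omega$ whose $L_0$ defines a grading by $\frac1r\Z_{\ge0}$, for some integer $r\geq 1$, with $V_0=\C\1$. Throughout, $V$ is conical, and $a^1,\dots,a^N$ are homogeneous strong generators of weights $\Delta_i>0$. Since $T=\omega_{(0)}$, a subspace stable under all modes is an ideal.

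\subsection{Associated varieties}
Let $C_2(V)$ be the span of the vectors $a_{(n)}b$ with $n\le-2$. The products $a_{(-1)}b$ and $a_{(0)}b$ make $R_V=V/C_2(V)$ a finitely generated Poisson algebra. A point $x\in X_V$ is the same thing as a functional $\varphi:V\to\C$ such that
\begin{equation}\label{eq:phi}
\varphi(\1)=1,\quad \varphi(a_{(-1)}b)=\varphi(a)\varphi(b),\quad \varphi(a_{(n)}b)=0\quad(n\le-2).
\end{equation}
Let $e(x)$ be the dimension of the cotangent space of the scheme $\Spec R_V$ at $x$. Let $d(x)$ be the rank of the Poisson bracket on this space, that is, the dimension of the leaf through $x$.

If $V$ is quasi-lisse, every irreducible component $Z$ of $X_V$ is the closure of a leaf (see \cite[\S2]{AK}). Therefore
\begin{equation}\label{eq:generic}
d(x)=\dim_xX_V=\dim Z\qquad\text{for generic }x\in Z.
\end{equation}

\subsection{Free fields}
For $c>0$ let $F_c(t)=\prod_{k\ge0}(1-e^{-t(k+c)})^{-1}$. Then
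\begin{equation}\label{eq:free}
F_c(t)\asymp e^{\pi^2/6t}.
\end{equation}
For $c=1$ this follows from the transformation law of the Dedekind eta function. The general case follows because $F_c$ decreases in $c$ and $F_{c+1}=(1-e^{-tc})F_c$. The character of $S_d$ is $F_{1/2}^{\,d}$.

\section{Some results on monomial bases}\label{sec:mon}

\subsection{}
Let $P$ be the polynomial ring in variables $y_{i,k}$, where $i$ runs over a finite set and $k\ge0$. A \emph{staircase} is a nonempty set $\M$ of monomials which contains all divisors of its elements. For a tuple $c=(c_i)$ of real numbers, put $\wt_c(y_{i,k})=k+c_i$, extend additively to monomials, and set
\[
Z_c(\M)=\sum_{y\in\M}e^{-t\wt_c(y)}.
\]
We say that $c$ is \emph{allowed} if the finitely many variables with $\wt_c\le0$ occur in $\M$ with bounded exponents. We write $Z_{1/2}$ when every $c_i$ is $1/2$.

\begin{Th}\label{Th:stair}
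Let $\M$ be a staircase. If $c$ and $c'$ are allowed, then $Z_c(\M)\asymp Z_{c'}(\M)$.
\end{Th}

For $a\in V_\Delta$ and $n\in\Z-\Delta$, the mode $a_n=a_{(n+\Delta-1)}$ lowers weights by $n$. Let $m_i\in(0,1]$ be determined by $m_i+\Delta_i\in\Z$. For a monomial $y$ in the $y_{i,k}$, $1\le i\le N$, let $A(y)$ be the operator obtained by substituting $a^i_{m_i+k}$ for $y_{i,k}$, with the factors in a fixed order. Let $V'=\bigoplus_\Delta V_\Delta^*$, and let $\varepsilon\in V_0^*$ satisfy $\varepsilon(\1)=1$.

\begin{Th}\label{Th:dual}
Suppose that $V$ is simple. Then there is a staircase $\M'$ such that the functionals $\varepsilon\circ A(y)$, $y\in\M'$, form a basis of $V'$. In particular $\chi_V=Z_{(m_i)}(\M')$.
\end{Th}

\subsection{}
We recall a standard fact, due to Macaulay.

\begin{Lem}\label{Lem:mac}
Let $\mathfrak a\subsetneq P$ be an ideal, homogeneous for some $\wt_c$ with all $c_i>0$. Then some staircase is a basis of $P/\mathfrak a$.
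\end{Lem}
\begin{proof}
Enumerate the variables and order the monomials lexicographically. The graded pieces of $P$ are finite-dimensional. Hence the monomials which are not the leading monomial of a homogeneous element of $\mathfrak a$ form a basis of $P/\mathfrak a$. They form a staircase because the order is multiplicative.
\end{proof}

\subsection{Proof of Theorem \ref{Th:stair} and Theorem \ref{Th:dual}}

\begin{proof}[Proof of Theorem \ref{Th:stair}]
Choose an integer $K\ge 0$ with all $K+c_i$ and $K+c'_i$ positive. Let $\M^K$ consist of the elements of $\M$ involving only variables with $k\ge K$. The sum over the possible exponents of any one of the other variables is $O(1/t)$. Since $\M$ is a staircase,
\[
Z_c(\M^K)\le Z_c(\M)\preceq Z_c(\M^K),
\]
and likewise for $c'$. After renumbering, we may thus assume that all $c_i,c'_i$ are positive. Comparing both tuples with their maximum, we may also assume $c_i\le c_i'$. Then $Z_{c'}(\M)\le Z_c(\M)$.

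Take independent exponential random variables $\xi_{i,k}$ of mean $1$. Let $y^{(c)}$ be the monomial in which $y_{i,k}$ has exponent $\lfloor \xi_{i,k}/t(k+c_i)\rfloor$. Almost surely only finitely many exponents are nonzero. The probability that $y^{(c)}$ equals a given $y$ is $e^{-t\wt_c(y)}/\prod_iF_{c_i}$. Now $y^{(c')}$ divides $y^{(c)}$, so $y^{(c)}\in\M$ implies $y^{(c')}\in\M$. Therefore
\[
\frac{Z_c(\M)}{\prod_iF_{c_i}}\le\frac{Z_{c'}(\M)}{\prod_iF_{c'_i}},
\]
and \eqref{eq:free} gives $Z_c(\M)\preceq Z_{c'}(\M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:dual}]
Let $V'_{[s]}$ be the span of the functionals $\varepsilon\circ a^{i_1}_{n_1}\cdots a^{i_l}_{n_l}$, with arbitrary modes and $\sum_j\Delta_{i_j}\le s$. We claim that
\begin{equation}\label{eq:order}
V'_{[s]}\circ u_n\subset V'_{[s+\Delta]}\qquad(u\in V_\Delta).
\end{equation}
Indeed, $u$ is a combination of vectors $a^{i_1}_{(-k_1-1)}\cdots a^{i_l}_{(-k_l-1)}\1$ with $\sum_j\Delta_{i_j}\le\Delta$, and we apply \eqref{eq:assoc} repeatedly. The sums are finite on $V'$, since an element of $V_\Gamma^*$ is killed by every mode which raises weights by more than $\Gamma$.

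By \eqref{eq:order}, the annihilator in $V$ of the graded subspace $\bigcup_sV'_{[s]}$ is an ideal. It does not contain $\1$, so it is zero. Thus the $V'_{[s]}$ exhaust $V'$.

By \eqref{eq:comm} and \eqref{eq:order}, the modes of the generators commute on the associated graded space $\gr V'$. The class of $\varepsilon$ generates $\gr V'$. It is killed by $a^i_n$ for $n\le0$, because $\varepsilon\circ a^i_n\in\C\varepsilon$ and $\Delta_i>0$. Hence $\gr V'=P/\mathfrak a$, where $y_{i,k}$ acts as $a^i_{m_i+k}$ and $\mathfrak a$ is homogeneous for $\wt_{(m_i)}$. The basis given by Lemma \ref{Lem:mac} lifts to a basis of $V'$.
\end{proof}

\section{The completion at a point}\label{sec:comp}

Fix $x\in X_V$. Let $\varphi$ be as in \eqref{eq:phi} and $\m=\ker\varphi$.

\subsection{The filtration}
Assign to an expression
\begin{equation}\label{eq:mono}
b^1_{(-k_1-1)}\cdots b^l_{(-k_l-1)}\1\qquad(b^j\in\m,\ k_j\ge0)
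\end{equation}
the \emph{degree} $\sum_j(2k_j+1)$. Let $J^p$ be the span of those of degree at least $p$. Then $J^p=V$ for $p\le0$, and $J^1=\m$.

\begin{Lem}\label{Lem:J}
$(J^p)_{(n)}J^q\subset J^{p+q-2n-2}$ for all $n\in\Z$.
\end{Lem}
\begin{proof}
We first show that $b_{(n)}v\in J^{q-2n-1}$ for $b\in\m$ and $v$ an expression \eqref{eq:mono} of degree $q$, by induction on its length. This is clear if $n<0$ or $v=\1$. Otherwise write $v=c_{(m)}v'$, with $v'$ of degree $q+2m+1$. By \eqref{eq:comm},
\[
b_{(n)}v=c_{(m)}b_{(n)}v'+\sum_{j\ge0}\binom nj(b_{(j)}c)_{(n+m-j)}v'.
\]
The induction hypothesis handles the first term. Write $b_{(j)}c=\alpha\1+e$ with $e\in\m$. The contribution of $e$ lies in $J^{q-2n+2j}$ by induction. That of $\alpha\1$ is zero unless $m=j-n-1$, and then it lies in $J^{q-2n+2j-1}$.

The lemma now follows from \eqref{eq:assoc}, by induction on the length of an expression in $J^p$.
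\end{proof}

\subsection{The graded algebra}
By Lemma \ref{Lem:J}, $G=\bigoplus_pJ^p/J^{p+1}$ is a graded vertex algebra with $G^0=\C\1$. The image of $J^p$ in $R_V$ is the $p$-th power of the maximal ideal of $x$, and $C_2(V)\subset J^2$. So $G^1$ is the cotangent space of $\Spec R_V$ at $x$, and
\begin{equation}\label{eq:G1}
[b_\lambda c]=\{b,c\}(x)\1\qquad(b,c\in G^1).
\end{equation}
In particular the operators $b_{(-k-1)}$, $b\in G^1$, $k\ge0$, commute. They generate $G$ from $\1$. Thus, if $b^1,b^2,\dots$ is a finite spanning set of $G^1$, then $y_{i,k}\mapsto b^i_{(-k-1)}$ identifies $G$ with a quotient of $P$. It follows that $\dim V/J^p<\infty$.

\subsection{The completion and its ideals}
Let $\hV=\varprojlim V/J^p$. We write $J^p$ also for the induced filtrations on $\hV$, its subspaces and its quotients. The functional $\varphi$ and all products extend to $\hV$ by continuity. The identities \eqref{eq:comm}--\eqref{eq:jac} remain valid, since their $j$-th terms tend to zero uniformly by Lemma \ref{Lem:J}.

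A $\lambda$-bracket in $\hV$ is a power series in $\lambda$. If $\lambda$ is given degree $2$, the bracket of elements of $J^p$ and $J^q$ has degree at least $p+q-2$.

A \emph{closed ideal} is a closed subspace stable under all modes. Every proper closed ideal of $\hV$ lies in $\ker\varphi$. Indeed, if $\varphi(u)=1$, then $v\mapsto v_{(-1)}u$ induces the identity on $G$ and so is bijective.

For a filtered space $Q$ we put
\[
h_Q(t)=\sum_{p\ge0}e^{-tp/2}\dim J^pQ/J^{p+1}Q.
\]

\section{Estimate on the Hilbert series}\label{sec:est}

\begin{Th}\label{Th:estimate}
Let $V$ be a simple conical vertex algebra, $x\in X_V$, and $Q=\hV/I$ for a proper closed ideal $I$. Then $V\to Q$ is injective and $h_Q\asymp\chi_V$.
\end{Th}
\begin{proof}
The kernel of $V\to Q$ is a proper ideal, hence zero. For the estimate we use the formula
\[
\sum_ie^{-ts_i}=t\int_0^\infty\#\{i:s_i\le s\}\,e^{-ts}ds\qquad(s_i\ge0),
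\]
which turns an inequality of counting functions into an inequality of series.

\smallskip
\textbf{Step 1.} We show that $h_Q\preceq\chi_V$. The vectors $b^i=a^i-\varphi(a^i)\1$ span $G^1$. By Lemma \ref{Lem:mac}, $G$ has a staircase basis $\M$ in the operators $b^i_{(-k-1)}$, so that $h_{\hV}=Z_{1/2}(\M)$. For $y\in\M$, let $v(y)\in V$ be a corresponding expression \eqref{eq:mono}. These vectors are linearly independent, and all components of $v(y)$ have conformal weight at most $\wt_{(\Delta_i)}(y)$. Hence $Z_{(\Delta_i)}(\M)\le\chi_V$. By Theorem \ref{Th:stair},
\[
h_Q\le h_{\hV}=Z_{1/2}(\M)\asymp Z_{(\Delta_i)}(\M)\le\chi_V.
\]

\smallskip
\textbf{Step 2.} We show that $\chi_V\preceq h_Q$. Let $\M'$ be as in Theorem \ref{Th:dual}, and consider the continuous functionals
\[
\varphi_y=\varphi\circ A(y)\qquad(y\in\M')
\]
on $\hV$. They vanish on $I$, since $A(y)I\subset I\subset\ker\varphi$.

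They are linearly independent. Indeed, if $n=\wt_{(m_i)}(y)$, then $\varphi_y$ vanishes on $V_\Delta$ for $\Delta<n$ and agrees with $\varepsilon\circ A(y)$ on $V_n$. Restricting a nontrivial relation to $V_n$, for the least $n$ occurring in it, would contradict Theorem \ref{Th:dual}.

Put $c_i=m_i+\Delta_i-\frac12$. The mode $a^i_{m_i+k}$ is $a^i_{(l)}$ with $l=k+m_i+\Delta_i-1\ge0$, so it equals $b^i_{(l)}$. By Lemma \ref{Lem:J} it lowers the degree by at most $2l+1=2(k+c_i)$. Hence $\varphi_y$ vanishes on $J^{p+1}$ whenever $2\wt_c(y)\le p$. Therefore
\[
\#\{y\in\M':\wt_c(y)\le p/2\}\le\dim Q/J^{p+1}Q
\]
for all $p$. Theorem \ref{Th:stair} gives $\chi_V=Z_{(m_i)}(\M')\asymp Z_c(\M')\le h_Q$.
\end{proof}

\section{Vanishing of cohomology and the splitting}\label{sec:split}

\subsection{The decomposition of $G$}
Let $d=d(x)$. Write $G^1=U\oplus U^0$, where $U^0$ is the radical of the form \eqref{eq:G1}. Choose bases $b^1,\dots,b^d$ and $b_1,\dots,b_d$ of $U$ with $[{b^i}_\lambda b_j]=\delta_{ij}\1$, and let $[{b^i}_\lambda b^j]=\Omega^{ij}\1$. The operators
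\begin{equation}\label{eq:weyl}
u_{i,k}=k!\,(b_i)_{(-k-1)},\qquad \partial_{i,k}=\frac{1}{k!}\,b^i_{(k)}\qquad(k\ge0)
\end{equation}
satisfy the relations of coordinates and partial derivatives. In multi-index notation, put
\begin{equation}\label{eq:pi}
\pi=\sum_\alpha\frac{(-1)^{|\alpha|}}{\alpha!}u^\alpha\partial^\alpha.
\quad\text{Then}\quad
\partial_{i,k}\pi=0,\quad \pi u_{i,k}=0,\quad
\sum_\alpha\frac{u^\alpha\pi\partial^\alpha}{\alpha!}=1.
\end{equation}
Hence $G=\C[u_{i,k}]\otimes\bar B=S_d\otimes\bar B$, where $\bar B$ is the joint kernel of the $\partial_{i,k}$. Since $G$ is generated by $G^1$, the subalgebra $\bar B$ is generated by $U^0$.

\subsection{The variational complex}
Put $D_i^\lambda=[{b^i}_\lambda\,\cdot\,]=\sum_k\lambda^k\partial_{i,k}$. Let $\Omega^s$ be the space of families $X_{i_1\dots i_s}(\lambda_1,\dots,\lambda_s)\in G[\lambda_1,\dots,\lambda_s]$ which are alternating under simultaneous permutations of the indices and the variables. Define
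\[
(\delta X)_{i_0\dots i_s}(\lambda_0,\dots,\lambda_s)=\sum_{a=0}^s(-1)^aD_{i_a}^{\lambda_a}X_{i_0\dots\widehat{i_a}\dots i_s}(\lambda_0,\dots,\widehat{\lambda_a},\dots,\lambda_s),
\]
and let $T$ act on $\Omega^s$ as $T+\lambda_1+\dots+\lambda_s$. It commutes with $\delta$, because $D_i^\lambda T=(T+\lambda)D_i^\lambda$. The following is the usual exactness of the variational complex (cf.\ \cite{BDK}).

\begin{Lem}\label{Lem:var}
$H^s(\Omega^\bullet/T\Omega^\bullet,\delta)=\{0\}$ for $s\ge1$.
\end{Lem}
\begin{proof}
Read the coefficient of $\lambda_1^{k_1}\cdots\lambda_s^{k_s}$ as that of $du_{i_1,k_1}\wedge\dots\wedge du_{i_s,k_s}$. Then $\Omega^\bullet$ is the de Rham complex of $\C[u_{i,k}]$ tensored with $\bar B$, and $T$ acts by $u_{i,k}\mapsto u_{i,k+1}$ together with its action on $\bar B$. The contraction $\iota$ with $\sum u_{i,k}\partial_{i,k}$ commutes with $T$. The operator $\delta\iota+\iota\delta$ is the total degree in $u$ and $du$, which is invertible on $\Omega^s$ for $s\ge1$.
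\end{proof}

\subsection{The decomposition of $\hV$}

\begin{Pro}\label{Pro:frame}
The vectors $b^i$ have lifts to $J^1\hV$ which satisfy $[{b^i}_\lambda b^j]=\Omega^{ij}\1$.
\end{Pro}
\begin{proof}
Suppose that we have lifts for which the relation holds up to terms of degree at least $p$. Any lifts have this property for $p=1$. Let $E^{ij}(\lambda)\in G[\lambda]$ be the degree $p$ part of the error. By \eqref{eq:jac},
\begin{align*}
E^{ij}(\lambda)+E^{ji}(\mu)&\equiv0\pmod{T+\lambda+\mu},\\
D_i^\lambda E^{jl}(\mu)-D_j^\mu E^{il}(\lambda)+D_l^\nu E^{ij}(\lambda)&\equiv0\pmod{T+\lambda+\mu+\nu}.
\end{align*}
Thus $X_{ij}(\lambda,\mu)=\frac12(E^{ij}(\lambda)-E^{ji}(\mu))$ is a cocycle in $\Omega^2/T\Omega^2$. By Lemma \ref{Lem:var} it is a coboundary. Every class in $\Omega^1/T\Omega^1$ has a representative independent of $\lambda$, and $\delta$ has degree $-1$. So there are $c^i\in G^{p+1}$ with $E^{ij}(\lambda)\equiv D_i^\lambda c^j-D_j^\mu c^i$, that is,
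\[
E^{ij}(\lambda)=[{b^i}_\lambda c^j]+[{c^i}_\lambda b^j].
\]
Subtract from $b^i$ a lift of $c^i$ to $J^{p+1}$. The brackets of two such corrections have degree at least $2p\ge p+1$. Hence the new error has degree at least $p+1$. The successive corrections converge in $\hV$.
\end{proof}

Fix such lifts, and define $u_{i,k}$, $\partial_{i,k}$ and $\pi$ on $\hV$ by \eqref{eq:weyl} and \eqref{eq:pi}. The sums converge, because $u^\alpha\hV$ tends to zero in the filtration as $\alpha$ leaves finite sets. Let $\hB\subset\hV$ be the joint kernel of the $\partial_{i,k}$. By \eqref{eq:comm}, it is a closed subalgebra whose modes commute with those of the $b^i$.

\begin{Pro}\label{Pro:split}
We have $\hV=\prod_\alpha u^\alpha\hB$, the completed tensor product of $S_d$ and $\hB$, and $\gr\hB=\bar B$. If $V$ is simple and $\widehat K\subset\hB\cap\ker\varphi$ is a closed ideal of $\hB$, then $V$ embeds densely in $\prod_\alpha u^\alpha(\hB/\widehat K)$, and
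\[
\chi_V(t)\asymp e^{\pi^2d/6t}\,h_{\hB/\widehat K}(t).
\]
\end{Pro}
\begin{proof}
The decomposition follows from \eqref{eq:pi}, and by \eqref{eq:assoc} the products are those of the tensor product. The operators $u_{i,k}$ and $\partial_{i,k}$ have degrees $\pm(2k+1)$. Thus $\pi$ preserves the filtration and induces the projection $G\to\bar B$. It follows that $\gr\hB=\bar B$ and that $J$ is the tensor product filtration.

The subspace $\prod_\alpha u^\alpha\widehat K$ is a proper closed ideal of $\hV$. The quotient has Hilbert series $F_{1/2}^{\,d}\,h_{\hB/\widehat K}$. Now apply Theorem \ref{Th:estimate} and \eqref{eq:free}.
\end{proof}

\begin{Co}\label{Co:bounds}
If $V$ is simple and conical, then $d(x)\le\gro(V)\le e(x)$ for all $x\in X_V$.
\end{Co}
\begin{proof}
We have $F_{1/2}^{\,d(x)}\le h_{\hV}\le F_{1/2}^{\,e(x)}$ and $h_{\hV}\asymp\chi_V$.
\end{proof}

\section{The reduction at a generic point}\label{sec:red}

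In this section we assume that $d=d(x)=\dim_xX_V$. We show that $\hB$ is then the completion of a lisse vertex algebra.

\subsection{The degree operator}
Let $\widehat C_2$ be the closed span of the vectors $a_{(-2)}b$ with $a,b\in\hB$. Put $R=\hB/\widehat C_2$ and $\mathfrak n=\hB\cap\ker\varphi$.

\begin{Lem}\label{Lem:R}
$R$ is a finite-dimensional local algebra.
\end{Lem}
\begin{proof}
The analogous quotient of $\hV$ is the completed local ring of $R_V$ at $x$, which is Noetherian of dimension $d$. By Proposition \ref{Pro:split} it equals $R[[b_1,\dots,b_d]]$. So $R$ is Noetherian and local of dimension zero, with residue field $\C$.
\end{proof}

Let $\omega'=\pi(\omega)\in\hB$. The projection $\pi$ commutes with the modes of $\hB$. It also commutes with $T$, which preserves its image and its kernel. By skew-symmetry, $\pi[v_\lambda a]=[\pi(v)_\lambda a]$ for $v\in\hV$ and $a\in\hB$. Hence $\omega'_{(0)}=T$ on $\hB$. Put $H=\omega'_{(1)}$. Then $H\1=0$, and \eqref{eq:comm} gives
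\begin{equation}\label{eq:H}
H(a_{(n)}b)=(Ha)_{(n)}b+a_{(n)}Hb-(n+1)a_{(n)}b\qquad(a,b\in\hB).
\end{equation}
So $H$ induces a derivation of $R$. A derivation preserves the nilradical, which is the maximal ideal of $R$. Thus $H\mathfrak n\subset\mathfrak n$.

Since $\bar B$ is generated in degree one, $J^p\hB$ is the closed span of the expressions \eqref{eq:mono} of degree at least $p$ with all $b^j\in\mathfrak n$. By \eqref{eq:H} it is stable under $H$. Decomposing the finite-dimensional spaces $\hB/J^p\hB$ into generalized eigenspaces and passing to the limit, we obtain
\[
\hB=\prod_{h\in\C}B_h,\qquad (B_h)_{(n)}B_{h'}\subset B_{h+h'-n-1},\qquad \varphi(B_h)=0\quad(h\ne0).
\]
Choose $e^i\in\mathfrak n\cap B_{h_i}$ whose classes form a basis of the maximal ideal of $R$.

\begin{Pro}\label{Pro:finite}
For every real $n$, the space $\bigoplus_{\re h\le n}B_h$ is finite-dimensional. The direct sum $B=\bigoplus_hB_h$ is a vertex algebra with $R_B=R$.
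\end{Pro}
\begin{proof}
We use the filtration of Li \cite{Li}, as in \cite{A2}. Let $F^p$ be the closed span of the vectors
\[
c^1_{(-k_1-1)}\cdots c^l_{(-k_l-1)}\1\qquad\Big(c^j\in\hB,\ k_j\ge 0,\ \sum_jk_j\ge p\Big).
\]
Then $F^p\subset J^{2p}$, $TF^p\subset F^{p+1}$ and $\widehat C_2\subset F^1$. The induction of Lemma \ref{Lem:J} shows that $a_{(m)}F^p\subset F^{p-m-1}$ for all $a\in\hB$ and $m\in\Z$. By \eqref{eq:comm}, the operators $a_{(-k-1)}$, of degree $k$, commute on $\gr_F\hB$. By \eqref{eq:assoc}, they vanish there if $a\in\widehat C_2$.

Let $y_{i,k}\in P$ act as $e^i_{(-k-1)}$. By the above, $P\cdot\1$ is dense in each $F^p/F^{p+1}$. The annihilator of $\1$ in $P$ contains a power of each $y_{i,0}$, by Lemma \ref{Lem:R}. It is stable under the derivation $y_{i,k}\mapsto(k+1)y_{i,k+1}$ induced by $T$, and hence so is its radical. Therefore it contains some power $y_{i,k}^{\nu(i,k)}$ of every variable. In particular $P\cdot\1$ is finite-dimensional in each degree, so it is all of $\gr_F\hB$.

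For a monomial $y$, let $v(y)\in\hB$ be the corresponding product of modes, in a fixed order, applied to $\1$. We have shown that the $v(y)$ with all exponents less than $\nu(i,k)$ span a dense subspace of $\hB$. Each $v(y)$ lies in some $B_h$ with $\re h=\wt_{(\re h_i)}(y)$. Only finitely many of these monomials have weight at most $n$. As the projections to the $B_h$ are continuous, the first assertion follows.

Consequently $a_{(m)}b=0$ for $a,b\in B$ and $m\gg0$, so $B$ is a vertex algebra. Finally, $\widehat C_2$ is the closure of the graded subspace $C_2(B)$, so $R_B=R$.
\end{proof}

\subsection{The simple quotient}
Every ideal of $B$ is graded, because $H$ is a mode. If an ideal is not contained in $\ker\varphi$, it contains some $u\in B_0$ with $\varphi(u)=1$. The map $v\mapsto v_{(-1)}u$ is then injective, hence bijective, on $B_0$, so the ideal contains $\1$. Thus $B$ has a unique maximal ideal $K$, and $K\subset\ker\varphi$. We call
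\[
W=B/K
\]
a \emph{reduction of $V$ at $x$}. It is simple, graded and lisse. The closure $\widehat K$ of $K$ is a closed ideal of $\hB$, and $\hB/\widehat K=\prod_hW_h$.

\begin{Pro}\label{Pro:hW}
$h_{\hB/\widehat K}\asymp\chi_W$.
\end{Pro}
\begin{proof}
The classes of the $e^i$ span $U^0$, since $\widehat C_2\subset J^2$. By Lemma \ref{Lem:mac}, the quotient $\gr(\hB/\widehat K)$ of $\bar B$ has a staircase basis $\M$ in the operators $e^i_{(-k-1)}$. So $h_{\hB/\widehat K}=Z_{1/2}(\M)$.

The images of the $v(y)$, $y\in\M$, are homogeneous and linearly independent, and span a dense subspace of $\prod_hW_h$. So they form a basis of $W$, and $\chi_W=Z_{(\re h_i)}(\M)$. The tuple $(\re h_i)$ is allowed by Proposition \ref{Pro:finite}. Now apply Theorem \ref{Th:stair}.
\end{proof}

\section{Growth of characters}\label{sec:main}

\subsection{Positivity of the growth}

\begin{Th}\label{Th:pos}
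Let $W$ be a reduction as in section \ref{sec:red}. If $W\ne\C$, then $\gro(W)>0$.
\end{Th}
\begin{proof}
The functional $\varphi$ descends to $W$. Its kernel is nonzero and graded, and it is not an ideal. So there are $a\in W_{h}\cap\ker\varphi$, $b\in W_{h'}$ and $j\in\Z$ such that $c=b_{(j)}a$ satisfies $\varphi(c)=1$. Then $h+h'=j+1$, and $j\ge0$ by \eqref{eq:phi}. Let $\ell$ bound the orders of locality among $a$ and $b$.

Fix $m\ge1$. In the variables $z=(z_1,\dots,z_m)$ and $w=(w_1,\dots,w_m)$, put
\begin{align*}
\mathbf a(w)&=\prod_{i<l}(w_i-w_l)^\ell\,a(w_1)\cdots a(w_m)\1\ \in W[[w]],\\
\Psi(z,w)&=\prod_{i<l}(z_i-z_l)^\ell\,\varphi\big(b(z_1)\cdots b(z_m)\mathbf a(w)\big).
\end{align*}
For a series $\Phi\in\C[[z^{\pm1}]][[w]]$, let $\rk_n\Phi$ be the rank of its matrix of coefficients. Here the rows are indexed by all monomials in $z$, and the columns by the monomials in $w$ of degree at most $n$. Each column of $\Psi$ is the image of a coefficient of $\mathbf a(w)$ under a fixed linear map. Hence
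\begin{equation}\label{eq:rk}
\rk_n\Psi\le\dim W_{\le n+m|h|},\qquad\text{where }W_{\le s}=\bigoplus_{\re h''\le s}W_{h''}.
\end{equation}

By locality and homogeneity, $f=\prod_{i,l}(z_i-w_l)^\ell\,\Psi$ is a polynomial of degree at most $2\ell m^2$. Write $f=\sum_\alpha(z-w)^\alpha f_\alpha(w)$. We claim that $f_\alpha\ne0$ for some $\alpha$ with all $\alpha_i<\ell$. Otherwise the rational function
\[
\prod_i(z_i-w_i)^j\,\varphi\big(b(z_1)\cdots b(z_m)a(w_1)\cdots a(w_m)\1\big)
\]
would be a sum of terms, each regular along some divisor $z_i=w_i$. Its iterated residue at $z_1=w_1,\dots,z_m=w_m$ would then vanish. But by associativity this residue is $\varphi(c(w_1)\cdots c(w_m)\1)$, whose constant term is $\varphi(c)^m=1$.

Choose such an $\alpha$ minimal for the product order, and put
\[
\Phi=f\prod_i(z_i-w_i)^{-\alpha_i-1}=D\Psi,\qquad
D=\prod_{i\ne l}(z_i-w_l)^\ell\prod_i(z_i-w_i)^{\ell-\alpha_i-1},
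\]
expanded in nonnegative powers of $w$. The polynomial $D$ has degree less than $\ell m$ in each $z_i$, so it involves at most $(\ell m)^m$ monomials in $z$. Hence
\[
\rk_n\Phi\le(\ell m)^m\rk_n\Psi.
\]
By the minimality of $\alpha$, the part of $\Phi$ with negative exponents in all the $z_i$ is
\[
f_\alpha(w)\prod_i(z_i-w_i)^{-1}=\sum_{k\in\Z_{\ge0}^m}z_1^{-k_1-1}\cdots z_m^{-k_m-1}\,w^kf_\alpha(w).
\]
The polynomials $w^kf_\alpha(w)$ with all $k_i<2\ell m$ are linearly independent and have degree at most $n=4\ell m^2$. So $\rk_n\Phi\ge(2\ell m)^m$.

Together with \eqref{eq:rk}, this gives $\dim W_{\le Cm^2}\ge2^m$ for all $m$, where $C=4\ell+|h|$. Thus $\chi_W(t)\ge2^me^{-tCm^2}$. Taking $m=\lfloor(\log2)/2Ct\rfloor$, we obtain
\[
\liminf_{t\to+0}t\log\chi_W(t)\ge\frac{(\log2)^2}{4C}>0.\qedhere
\]
\end{proof}

\subsection{Main theorem}

\begin{Th}\label{Th:main}
Let $V$ be a simple conical quasi-lisse vertex algebra, $Z$ an irreducible component of $X_V$ of dimension $d$, and $W$ a reduction of $V$ at a generic point of $Z$. Then $W$ is simple and lisse, $V$ embeds densely in $S_d\hot W$, and
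\begin{enumerate}
\item $\chi_V(t)\asymp e^{\pi^2d/6t}\chi_W(t)$ and $\gro(V)=d+\gro(W)$;
\item $\gro(V)=d$ if and only if $W=\C$.
\end{enumerate}
\end{Th}
\begin{proof}
By \eqref{eq:generic}, section \ref{sec:red} applies at a generic point of $Z$. The embedding and (1) follow from Proposition \ref{Pro:split} and Proposition \ref{Pro:hW}. Then (2) follows from (1) and Theorem \ref{Th:pos}.
\end{proof}

\begin{Co}\label{Co:main}
Let $V$ be a simple conical quasi-lisse vertex algebra and $d=\dim X_V$.
\begin{enumerate}
\item We have $d\le\gro(V)$. In particular $V$ is lisse if $\gro(V)<2$.
\item The following are equivalent: \textup{(a)} $\gro(V)=d$; \textup{(b)} $\chi_V(t)\asymp e^{\pi^2d/6t}$; \textup{(c)} there is a homomorphism $V\to\widehat S_d=\prod_\Delta(S_d)_\Delta$ with dense image.
\item These conditions hold if $\Spec R_V$ is generically reduced along some component.
\item If the normalized character of $V$ satisfies a monic modular linear differential equation of weight $0$ for $SL_2(\Z)$, with indicial roots $\rho_j$, then $d\le-24\min_j\re\rho_j$.
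\end{enumerate}
\end{Co}
An equation as in (4) exists whenever $V$ is $\Z$-graded (\cite{AK}).
\begin{proof}
(1) Apply Theorem \ref{Th:main} to a component of dimension $d$. Note that $d$ is even.

(2) Theorem \ref{Th:main} shows that (a) implies (c), and (b) clearly implies (a). Assume (c), and filter $\widehat S_d$ by twice the weight. The coefficient of the vacuum is a functional on $V$ satisfying \eqref{eq:phi}, so it defines a point $x$. The homomorphism preserves the filtrations and extends to $\hV$. By density the associated graded map is onto in degree one, hence in all degrees. So $\widehat S_d$ is a filtered quotient of $\hV$, and (b) follows from Theorem \ref{Th:estimate}.

(3) At a generic point $x$ of such a component we have $e(x)\le d$. Use (1) and Corollary \ref{Co:bounds}.

(4) The space of solutions is stable under $\tau\mapsto-1/\tau$. Hence $\chi_V(t)\preceq e^{-4\pi^2\rho/t}$ with $\rho=\min_j\re\rho_j$, and so $\gro(V)\le-24\rho$.
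\end{proof}

\begin{Rem}\label{Rem:final}$ $
\begin{enumerate}
\item Let $V=L_k(\g)$ with $k$ as in the Introduction. Theorem \ref{Th:main} gives $\gro(W)=\operatorname{rank}\g-h^\vee\dim\g/pq$, the effective central charge of the minimal series of \cite{FKW}.

\item The normalized characters of $L_{-4/3}(A_1)$ and $L_{-2}(D_4)$ are $\eta(3\tau)^3/\eta(\tau)^3$ and $E_4'(\tau)/240\eta(\tau)^{10}$ (\cite{AK}). Their growths $2$ and $10$ are the dimensions of the associated varieties. So $W=\C$, in agreement with the explicit realizations of \cite{BMR}.

\item Simplicity is needed in Theorem \ref{Th:estimate}. Let $V$ be the universal affine vertex algebra of $\mathfrak{sl}_2$ at an admissible level $-2+p/q$ with $q\ge2$, and let $x$ be nilpotent. The completion of $L_k(\mathfrak{sl}_2)$ at $x$ is a quotient of $\hV$ of growth $3-6/pq$, whereas $\gro(V)=3$.

\item We do not prove that $B$ is already simple, only that $\chi_B\asymp\chi_W$; this follows by applying Proposition \ref{Pro:split} and the proof of Proposition \ref{Pro:hW} with $\widehat K=0$. We also do not prove that $\omega'$ can be chosen to be a Virasoro element, that $W$ agrees with the BRST reduction when $V$ is affine, or that the embedding can be made algebraic. None of these statements is used above.
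\end{enumerate}
\end{Rem}

\end{document}
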